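\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Char}{\operatorname{Char}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ab}{\operatorname{ab}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\defterm}[1]{\textbf{#1}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
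\newtheorem{example}[theorem]{Example}

\title[Meridians and the Brumfiel--Hilden conjecture]{Centralizers of meridians and the Brumfiel--Hilden conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the centralizer of a meridian in the universal $\SL_2$-algebra of a knot group: it is free of rank two over the character ring. In particular, we prove the 1995 conjecture of Brumfiel and Hilden that the longitude is a polynomial in the meridian with coefficients in the character ring. The proof combines a trace identity with Nakayama's lemma, and applies to every knot over every commutative ring. As an application, we obtain for all knots the two-parameter deformation of the classical peripheral map which Berest and Samuelson predicted from the double affine Hecke algebra of type $C^\vee C_1$.
\end{abstract}

\maketitle
\tableofcontents

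\section{Introduction}

\subsection{Characters of knot groups}
The $\SL_2$-representations of a knot group carry a great deal of topological information, much of which is extracted by restricting them to the boundary torus. This restriction underlies the cyclic surgery theorem of Culler, Gordon, Luecke and Shalen \cite{CGLS}, and the definition of the $A$-polynomial \cite{CCGLS}. Brumfiel and Hilden \cite{BH} recast the theory in terms of a single noncommutative algebra, which remembers the scheme structure of the space of representations.

We begin with their definition. For a group $\pi$ and a commutative ring $k$, the \emph{Brumfiel--Hilden algebra} is
\[
H=H_k[\pi]=k[\pi]\Big/\Big\langle\, h(g+g^{-1})-(g+g^{-1})h \;\Big|\; g,h\in\pi \,\Big\rangle .
\]
We write $H^+\subset H$ for the central $k$-subalgebra generated by the elements $g+g^{-1}$. When $k=\C$, the algebra $H^+$ is the coordinate ring of the $\SL_2$-character scheme of $\pi$, and $g+g^{-1}$ is the function $\rho\mapsto\tr\rho(g)$ (see \cite{BH,PS}).

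Now let $\pi$ be the group of a knot $K\subset S^3$, with meridian $m$ and preferred longitude $\ell$. We write $\Char(K)=\Spec H^+_\C[\pi]$. The traces $x,y,z$ of $m$, $\ell$, $m\ell$ define the \emph{peripheral map} to the Cayley cubic,
\[
\alpha:\Char(K)\longrightarrow \Char(T^2)=\{x^2+y^2+z^2-xyz=4\}.
\]
Brumfiel and Hilden conjectured that for every knot, the image of the peripheral subgroup in $H$ lies in the subalgebra generated by $H^+$ and the meridian:
\begin{equation}\label{eqn:BH}
\ell\in H^+[m^{\pm1}].
\end{equation}
We follow the formulation of the conjecture in \cite{BS18}. The inclusion is easy to prove once $x^2-4$ has been inverted. Its content is therefore that no poles occur along $x=\pm2$, where the meridian is parabolic or central.

\subsection{The centralizer of a meridian}
Our first result settles the conjecture, in a sharpened form.

\begin{theorem}\label{mainthm:BH}
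Let $K\subset S^3$ be any knot and let $k$ be any commutative ring. There are unique elements $a_K,b_K\in H^+$ such that
\[
\ell=a_K+b_K\,m .
\]
In particular, the Brumfiel--Hilden conjecture holds for all knots.
\end{theorem}

We deduce this from a statement in which the longitude plays no role.

\begin{theorem}\label{mainthm:centralizer}
Let $\pi$ be a finitely generated group with infinite cyclic abelianization, which is normally generated by an element $m$. Let $k$ be any commutative ring. Then the centralizer of $m$ in $H_k[\pi]$ is a free $H^+$-module with basis $1,m$.
\end{theorem}

The hypotheses also hold for the groups of virtual knots and of higher-dimensional knots. We do not assume that $H^+$ is reduced, or that $x^2-4$ is a non-zero-divisor.

A representation $\rho:\pi\to\SL_2(R)$ extends to $H_\Z[\pi]$, because $\rho(g)+\rho(g)^{-1}$ is the scalar $\tr\rho(g)$. The case $k=\Z$ of Theorem \ref{mainthm:BH} thus has the following concrete consequence.

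\begin{corollary}\label{cor:reps}
For each knot there are two polynomials with integer coefficients in finitely many traces, with the following property. For every commutative ring $R$ and every $\rho:\pi\to\SL_2(R)$, their values $a(\rho)$, $b(\rho)$ satisfy $\rho(\ell)=a(\rho)+b(\rho)\rho(m)$.
\end{corollary}

\begin{remark}
If $\rho(m)$ and $\rho(\ell)$ are complex matrices with eigenvalues $M\neq\pm1$ and $L$ on a common eigenvector, then $b(\rho)=(L-L^{-1})/(M-M^{-1})$. If $\rho$ is a lift of the holonomy of a hyperbolic knot, then $b(\rho)$ is the cusp shape, up to sign. These quantities are therefore values of one regular function on the whole character scheme, defined over $\Z$.
\end{remark}

\subsection{Deformations of the peripheral map}
Theorem \ref{mainthm:BH} has a geometric reading. Consider the smooth affine surface
\[
Z=\Spec\cZ,\qquad \cZ=\C[x,a,b]\big/(a^2+abx+b^2-1).
\]
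This is the universal centralizer of $\SL_2$ (see \cite{BFM}). The map
\[
\varpi:Z\to\Char(T^2),\qquad (x,a,b)\mapsto\big(x,\ 2a+bx,\ ax+b(x^2-2)\big)
\]
is an isomorphism over $x\ne\pm2$, and contracts four lines to the four nodes of the Cayley cubic.

\begin{theorem}\label{mainthm:lift}
For every knot $K$, the functions $(x,a_K,b_K)$ define a morphism of schemes $\widetilde\alpha:\Char(K)\to Z$ with $\varpi\circ\widetilde\alpha=\alpha$.
\end{theorem}

Berest and Samuelson \cite{BS16} conjectured that the double affine Hecke algebra (DAHA) of type $C^\vee C_1$, with two of its four Hecke parameters set to $1$, acts on a nonsymmetric version of the skein module of a knot complement. At the classical value of $q$, the center of this algebra is the coordinate ring of a cubic surface \cite{Obl}. Their conjecture then predicts a canonical deformation of $\alpha$ to a map into that surface \cite{BS18}.

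Fix $t=(t_1,t_2)\in(\C^\times)^2$ and put $\tau_i=t_i-t_i^{-1}$. Let $\HH_t$ be the classical DAHA, with spherical idempotent $\ee$ and central elements $\mathsf x,\mathsf y,\mathsf z$ (see Definition \ref{def:DAHA}). The surface in question is
\[
S_t=\{x^2+y^2+z^2-xyz=4+\tau_1^2+\tau_2^2+\tau_1\tau_2\,x\}.
\]

\begin{theorem}\label{mainthm:deform}
Let $K$ be any knot, let $k=\C$, and write $a=a_K$, $b=b_K$.
\begin{enumerate}
\item The functions $x$ and
\begin{equation}\label{eqn:yz}
\begin{aligned}
y_t&=t_1(a+bx)+t_1^{-1}a+\tau_2\,b,\\
z_t&=t_1(ax+bx^2-b)-t_1^{-1}b+\tau_2\,(a+bx)
\end{aligned}
\end{equation}
define a morphism $\alpha_t:\Char(K)\to S_t$, and $\alpha_{(1,1)}=\alpha$.
\item There is a finitely generated $H^+$-module $N_K$, independent of $t$, with an $H^+$-linear action of $\HH_t$ such that $\ee N_K\cong H^+$. The elements $\mathsf x,\mathsf y,\mathsf z$ act on $N_K$ by $x,y_t,z_t$.
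\end{enumerate}
\end{theorem}

\begin{remark}
Theorem \ref{mainthm:deform} concerns the classical limit only. We make no claim about the conjecture of \cite{BS16} at other values of $q$.
\end{remark}

\subsection{Relation to earlier work}
The strongest previous results known to us are those of Berest and Samuelson \cite{BS18}. They verify \eqref{eqn:BH} for torus knots, two-bridge knots and certain pretzel knots, and show that it is preserved by connected sums and knot coverings. They also show that \eqref{eqn:BH}, together with a technical regularity hypothesis, yields the deformation of $\alpha$.

The module used in Section \ref{sec:deform} is theirs, up to sign conventions. Our contribution in that section is to build it once over the universal ring $\cZ$ and pull it back along $\widetilde\alpha$, which makes the regularity hypothesis unnecessary.

Both halves of our proof of Theorem \ref{mainthm:centralizer} have classical antecedents. The first rests on the fact that a meridian can act as a scalar only in a central representation. The same principle is used in \cite[Chapter 1]{CGLS} to compare orders of vanishing of trace functions on a smooth model of a curve of characters. The second half treats the central representations themselves. It is an analogue for the algebra $H$ of the fact that the nilpotent quotients of a knot group are cyclic (compare \cite{Sta}).

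\subsection{Structure of the paper}
Section \ref{sec:BHalg} collects the facts about Brumfiel--Hilden algebras that we need, and introduces two ideals attached to a meridian. In Section \ref{sec:Nakayama} we compare these ideals and prove Theorems \ref{mainthm:centralizer} and \ref{mainthm:BH}. Section \ref{sec:deform} contains the proofs of Theorems \ref{mainthm:lift} and \ref{mainthm:deform}. In Section \ref{sec:examples} we work out the trefoil, and show that Theorem \ref{mainthm:BH} extends neither to any other homology sphere nor to rank three.

\section{Brumfiel--Hilden algebras}\label{sec:BHalg}

This section fixes notation and records some identities. Lemmas \ref{lem:identities} and \ref{lem:finite} are standard \cite{BH}. We include their proofs because we allow an arbitrary ground ring.

\subsection{The involution and the trace}

\begin{notation}
Throughout Sections \ref{sec:BHalg} and \ref{sec:Nakayama}, $k$ is a commutative ring and $H=H_k[\pi]$. The $k$-linear anti-involution $g\mapsto g^{-1}$ of $k[\pi]$ preserves the defining ideal of $H$. We denote the induced anti-involution of $H$ by $A\mapsto\bar A$, and we put
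\[
\tr(A)=A+\bar A .
\]
The anti-involution fixes $H^+$ pointwise, so $\tr:H\to H^+$ is $H^+$-linear.
\end{notation}

\begin{lemma}\label{lem:identities}
For $A,B\in H$ and $g\in\pi$ we have $\tr(AB)=\tr(BA)$, and
\begin{gather}
g^{-1}=\tr(g)-g,\qquad g^2=\tr(g)\,g-1,\label{eqn:CH}\\
AB+BA=\tr(A)B+\tr(B)A+\tr(AB)-\tr(A)\tr(B).\label{eqn:polar}
\end{gather}
\end{lemma}

\begin{proof}
Since $\tr(g)$ is central, we have $\tr(hgh^{-1})=h\tr(g)h^{-1}=\tr(g)$ for $g,h\in\pi$. Hence $\tr(gh)=\tr(hg)$, and the first claim follows by bilinearity. Equation \eqref{eqn:CH} is immediate from the definition of $\tr$. For \eqref{eqn:polar}, substitute $\bar A=\tr(A)-A$ and $\bar B=\tr(B)-B$ into $\tr(AB)=AB+\bar B\bar A$.
\end{proof}

\begin{lemma}\label{lem:finite}
If $g_1,\dots,g_r$ generate $\pi$, then $H$ is spanned over $H^+$ by the $2^r$ products $g_{i_1}\cdots g_{i_s}$ with $s\ge0$ and $i_1<\dots<i_s$.
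\end{lemma}

\begin{proof}
By \eqref{eqn:CH}, the positive words in the $g_i$ span $H$ over $H^+$. Modulo the span of shorter words, \eqref{eqn:polar} lets us exchange two adjacent letters at the cost of a sign, and \eqref{eqn:CH} kills any word with two equal adjacent letters. The claim follows by induction on length.
\end{proof}

\subsection{Two ideals attached to a meridian}

\begin{notation}\label{not:meridian}
From now until the end of Section \ref{sec:Nakayama}, the pair $(\pi,m)$ is as in Theorem \ref{mainthm:centralizer}. The conjugates of $m$ generate $\pi$, and $\pi$ is finitely generated. We may therefore fix generators
\[
g_1=m,\ g_2,\ \dots,\ g_r
\]
of $\pi$, each of which is conjugate to $m$. We write $x=\tr(m)=\tr(g_i)$.
\end{notation}

\begin{definition}
The \defterm{commutator ideal} $\fc\subset H$ is the two-sided ideal generated by the elements $g_i-m$. The \defterm{meridional ideal} of $H^+$ is
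\[
J=\{\tr(mU)\mid U\in H,\ \tr(U)=0\}.
\]
\end{definition}

Note that $J$ is an ideal because $\tr$ is $H^+$-linear. The quotient of $\pi$ by the relations $g_i=m$ is its abelianization, which is infinite cyclic with generator $m$. The defining relations of $H$ hold in any commutative group algebra, so $\fc$ is the kernel of the natural map
\[
\ab:H\longrightarrow k[m^{\pm1}]
\]
onto the ring of Laurent polynomials.

\begin{lemma}\label{lem:ideals}
We have the following.
\begin{enumerate}
\item The ideal $\fc$ is finitely generated as an $H^+$-module.
\item The ideal $J$ contains $x^2-4$, and it contains $\tr(g_ig_j)-(x^2-2)$ for all $i,j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $H^+$ is central, $\fc$ is spanned over $H^+$ by the elements $A(g_i-m)B$, where $A$ and $B$ run through the finite spanning set of Lemma \ref{lem:finite}. This proves (1).

For (2), first note that $\tr(g_i^2)=x^2-2$ by \eqref{eqn:CH}. The element $U=m-m^{-1}$ has trace zero, and $\tr(mU)=x^2-4$. Next write $g_i=wmw^{-1}$ with $w\in\pi$, and take $U=w^{-1}(g_j-g_i)w$. Then $\tr(U)=0$ and
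\[
\tr(mU)=\tr\big(g_i(g_j-g_i)\big)=\tr(g_ig_j)-(x^2-2).\qedhere
\]
\end{proof}

\section{The centralizer of a meridian via Nakayama's lemma}\label{sec:Nakayama}

In this section we cover $\Spec H^+$ by two open sets. On the complement of the zero locus of $J$, the centralizer of $m$ is computed by a trace identity. On a neighbourhood of that zero locus, the whole algebra $H$ turns out to be generated by $m^{\pm1}$.

\subsection{Away from the zero locus of $J$}

\begin{proposition}\label{prop:identity}
Let $A,U\in H$. Suppose that $A$ commutes with $m$ and that $\tr(U)=0$. Then
\[
\tr(mU)\,A=\tr(AU)\,m-\tr(m^{-1}UA).
\]
In particular, $J\cdot A\subset H^++H^+m$.
\end{proposition}

\begin{proof}
We have $\bar U=-U$. Hence for every $B\in H$,
\[
\tr(BU)=\tr(UB)=UB-\bar BU .
\]
We apply this with $B=m$ and with $B=A$ to obtain
\begin{align*}
\tr(mU)A-\tr(AU)m&=(Um-m^{-1}U)A-(UA-\bar AU)m\\
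&=U(mA-Am)-\big(m^{-1}UA-\bar AUm\big).
\end{align*}
The first term vanishes by hypothesis. Since $\overline{m^{-1}UA}=-\bar AUm$, the expression in the last bracket is $\tr(m^{-1}UA)$.
\end{proof}

\subsection{Near the zero locus of $J$}
The next proposition is the main step of the argument.

\begin{proposition}\label{prop:Nakayama}
We have $\fc=J\fc$. Consequently there is an element $U_0\in H$ such that
\begin{equation}\label{eqn:U0}
\tr(U_0)=0\qquad\text{and}\qquad \big(1-\tr(mU_0)\big)\,\fc=0 .
\end{equation}
\end{proposition}

\begin{proof}
The $H^+$-module $\fc/J\fc$ is finitely generated by Lemma \ref{lem:ideals}(1), and it is annihilated by $J$. By Nakayama's lemma, it vanishes provided that $\fc=\fn\fc$ for every maximal ideal $\fn$ of $H^+$ containing $J$. Fix such an ideal $\fn$.

Since $x^2-4\in\fn$, there is a sign $\epsilon=\pm1$ with $x\equiv2\epsilon$ modulo $\fn$. Put $n_i=g_i-\epsilon$, and let $\fr\subset H$ be the two-sided ideal generated by $n_1,\dots,n_r$.

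We first show that $\fr$ is nilpotent modulo $\fn H$. By \eqref{eqn:CH} and \eqref{eqn:polar},
\begin{align*}
n_i^2&=(x-2\epsilon)\,g_i,\\
n_in_j+n_jn_i&=(x-2\epsilon)(g_i+g_j)+\big(\tr(g_ig_j)-x^2+2\big).
\end{align*}
Both right-hand sides lie in $\fn H$, by Lemma \ref{lem:ideals}(2). Thus the $n_i$ anticommute and square to zero in $H/\fn H$, so every product of more than $r$ of them vanishes there. The $n_i$ generate $H$ as an $H^+$-algebra by Lemma \ref{lem:finite}. We conclude that
\begin{equation}\label{eqn:nilp}
\fr^{\,r+1}\subset\fn H .
\end{equation}

Next we show that
\begin{equation}\label{eqn:perfect}
\fc=\fr\fc+\fc\fr .
\end{equation}
The right-hand side is a two-sided ideal contained in $\fc$, so it is enough to check that it contains each $g_i-m$. Write $g_i=wmw^{-1}$ with $w\in\pi$. If $\ab(w)=m^s$, then $w=m^s+c$ for some $c\in\fc$. Since $n_1=m-\epsilon$, we find
\[
g_i-m=(wm-mw)\,w^{-1}=(cm-mc)\,w^{-1}=(c\,n_1-n_1c)\,w^{-1}.
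\]
This lies in $\fc\fr+\fr\fc$, which proves \eqref{eqn:perfect}.

Iterating \eqref{eqn:perfect} gives
\[
\fc=\sum_{i+j=2r+1}\fr^{\,i}\,\fc\,\fr^{\,j}.
\]
In each summand one of $i,j$ is at least $r+1$. By \eqref{eqn:nilp} and the centrality of $\fn$, each summand lies in $\fn\fc$. Hence $\fc=\fn\fc$ for every $\fn\supset J$, and so $\fc=J\fc$.

Finally, as $\fc$ is finitely generated and $\fc=J\fc$, the determinant form of Nakayama's lemma provides $\theta\in J$ with $(1-\theta)\fc=0$. By the definition of $J$, we have $\theta=\tr(mU_0)$ for some $U_0$ of trace zero.
\end{proof}

\subsection{Proof of Theorem \ref{mainthm:centralizer}}
Fix $U_0$ as in \eqref{eqn:U0}, and put $\theta=\tr(mU_0)$. The submodule $H^++H^+m$ commutes with $m$. By \eqref{eqn:CH} it is a subalgebra containing $m^{-1}$.

Conversely, let $A\in H$ commute with $m$. Write $A=A_0+c$, where $A_0$ is a Laurent polynomial in $m$ with coefficients in $k$, and $c\in\fc$. Then $(1-\theta)A=(1-\theta)A_0$ by \eqref{eqn:U0}. Adding the expression for $\theta A$ from Proposition \ref{prop:identity}, we obtain
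\begin{equation}\label{eqn:formula}
A=(1-\theta)A_0-\tr(m^{-1}U_0A)+\tr(AU_0)\,m .
\end{equation}
Therefore $A\in H^++H^+m$.

It remains to check that $1$ and $m$ are linearly independent over $H^+$. Suppose that $a+bm=0$ with $a,b\in H^+$. Multiplying by $U_0$ and taking the trace gives $\theta b=0$. On the other hand, $\ab$ maps $H^+$ into $k[m+m^{-1}]$, and $k[m^{\pm1}]$ is free over this subring with basis $1,m$. Hence $\ab(b)=0$, that is, $b\in\fc$. By \eqref{eqn:U0} we get $(1-\theta)b=0$. Thus $b=0$, and then $a=0$. \qed

\subsection{Proof of Theorem \ref{mainthm:BH}}
The Wirtinger presentation shows that a knot group is generated by finitely many conjugates of $m$ and has infinite cyclic abelianization. The longitude commutes with the meridian, so Theorem \ref{mainthm:centralizer} gives both the existence and the uniqueness of $a_K$ and $b_K$. \qed

\begin{remark}
Since $\ab(\ell)=1$, equation \eqref{eqn:formula} gives the closed formulas
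\[
a_K=1-\tr(mU_0)-\tr(m^{-1}U_0\ell),\qquad b_K=\tr(\ell U_0).
\]
By uniqueness, these do not depend on the choice of $U_0$, and they are compatible with change of the ground ring.
\end{remark}

\section{Deformations via the universal centralizer}\label{sec:deform}

In this section $k=\C$. We carry out all computations over the ring $\cZ$, where $x^2-4$ is a non-zero-divisor, and pass to a particular knot only at the end.

\subsection{Proof of Theorem \ref{mainthm:lift}}
Apply the anti-involution to $\ell=a_K+b_Km$ and multiply. This gives
\[
1=\ell\bar\ell=(a_K+b_Km)(a_K+b_Km^{-1})=a_K^2+a_Kb_Kx+b_K^2 .
\]
Hence $(x,a,b)\mapsto(x,a_K,b_K)$ defines a homomorphism $\cZ\to H^+$. Taking traces gives $\tr(\ell)=2a_K+b_Kx$ and $\tr(m\ell)=a_Kx+b_K(x^2-2)$. These two equations say that $\varpi\circ\widetilde\alpha=\alpha$. \qed

\subsection{The double affine Hecke algebra}

\begin{definition}\label{def:DAHA}
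The algebra $\HH_t$ is generated over $\C$ by $T_1,T_2,T_3,T_4$, subject to the relations
\[
(T_i-t_i)(T_i+t_i^{-1})=0\quad(i=1,2),\qquad T_3^2=T_4^2=1,\qquad T_4T_3T_1T_2=1 .
\]
We put $\ee=(1+T_3)/2$, and
\[
\mathsf x=T_4T_3+(T_4T_3)^{-1},\qquad
\mathsf y=T_1T_3+(T_1T_3)^{-1},\qquad
\mathsf z=T_2^{-1}T_3+(T_2^{-1}T_3)^{-1}.
\]
\end{definition}

This is Sahi's algebra \cite{Sahi} in rank one, at $q=1$ and $t_3=t_4=1$. Changing the sign of $T_4$ identifies it with the algebra at $q=-1$, which is the specialization that arises in skein theory.

\begin{notation}
Let $E=\cZ[X]/(X^2-xX+1)$. Let $\iota:f\mapsto\bar f$ be its $\cZ$-algebra involution, which sends $X$ to $X^{-1}=x-X$. We put
\[
Y=a+bX,\qquad \delta=X-X^{-1},\qquad p=t_1X-t_1^{-1}X^{-1}+\tau_2 .
\]
Direct expansion gives
\begin{equation}\label{eqn:norms}
Y\bar Y=1,\qquad \delta\bar\delta=4-x^2,\qquad p\bar p=4-x^2+\tau_1^2+\tau_2^2+\tau_1\tau_2x .
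\end{equation}
The defining equation of $\cZ$ is monic in $a$, so $E$ is free over $\C[x]$. Hence $\delta$ is a non-zero-divisor, and $E$ embeds in $E'=E[\delta^{-1}]$. For $f=f_0+f_1X$ with $f_0,f_1\in\cZ$, we write
\[
\partial(f)=\frac{f-\bar f}{\delta}=f_1 .
\]
\end{notation}

We now regard the formulas \eqref{eqn:yz} as defining elements $y_t,z_t\in\cZ$.

\begin{lemma}\label{lem:cubic}
We have $y_t=\partial(pY)$ and $z_t=\partial(XpY)$. The triple $(x,y_t,z_t)$ satisfies the equation of $S_t$.
\end{lemma}

\begin{proof}
The first claim follows from the four values
\[
\partial(X^{-1}Y)=-a,\qquad \partial(Y)=b,\qquad \partial(XY)=a+bx,\qquad \partial(X^2Y)=ax+bx^2-b .
\]
For $f=f_0+f_1X$ we have $\partial(Xf)=f_0+xf_1$, and therefore
\[
\partial(f)^2+\partial(Xf)^2-x\,\partial(f)\,\partial(Xf)=f_0^2+xf_0f_1+f_1^2=f\bar f .
\]
Taking $f=pY$ gives $y_t^2+z_t^2-xy_tz_t=p\bar p$. By \eqref{eqn:norms}, this is the equation of $S_t$.
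\end{proof}

The operators in the next proposition are the classical limits of the usual Demazure--Lusztig operators of type $C^\vee C_1$ (see \cite{NS}).

\begin{proposition}\label{prop:operators}
The assignments
\[
T_1=t_1+p\,\delta^{-1}(Y\iota-1),\qquad T_2=XT_1+\tau_2,\qquad T_3=\iota,\qquad T_4=X\iota
\]
define a $\cZ$-linear action of $\HH_t$ on $E'$. The elements $\mathsf x,\mathsf y,\mathsf z$ act by $x,y_t,z_t$.
\end{proposition}

\begin{proof}
The ring $E'$ is free of rank two over $\cZ[(x^2-4)^{-1}]$. For $f,g\in E'$, the operator $f+g\iota$ has trace $f+\bar f$ and determinant $f\bar f-g\bar g$. Indeed, after extending scalars to $E'$, it is represented by the matrix $\left(\begin{smallmatrix}f&g\\ \bar g&\bar f\end{smallmatrix}\right)$. In this form,
\[
T_1=-\frac{\tau_1X^{-1}+\tau_2}{\delta}+\frac{pY}{\delta}\,\iota .
\]
Since $\bar\delta=-\delta$, the trace of $T_1$ is $\tau_1$, and the trace of $XT_1$ is $-\tau_2$. By \eqref{eqn:norms}, both operators have determinant
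\[
\frac{\tau_1^2+\tau_2^2+\tau_1\tau_2x-p\bar p}{4-x^2}=-1 .
\]

The Cayley--Hamilton theorem now gives $T_1^2-\tau_1T_1-1=0$ and $(XT_1)^{-1}=XT_1+\tau_2=T_2$. It follows that $T_2^2-\tau_2T_2-1=0$ and $T_1T_2=X^{-1}$. We also have $T_3^2=T_4^2=1$ and $T_4T_3=X$. Thus all the relations of Definition \ref{def:DAHA} hold.

Finally, each of the operators $T_4T_3=X$, $T_1T_3=T_1\iota$ and $T_2^{-1}T_3=XT_1\iota$ has determinant $1$. The sum of such an operator and its inverse is its trace. These three traces are $x$, $\partial(pY)$ and $\partial(XpY)$, so the last claim follows from Lemma \ref{lem:cubic}.
\end{proof}

Following \cite{BS18}, we now enlarge $E$ by one element of $E'$.

\begin{proposition}\label{prop:lattice}
Let $\eta=(1-Y)/\delta$. The submodule $N=E+E\eta$ of $E'$ is stable under $\HH_t$, and $\ee N=\cZ$.
\end{proposition}

\begin{proof}
Since $Y\bar Y=1$, we have $\bar\eta=\bar Y\eta$. Hence $N$ is stable under $\iota$. For $f\in E$ we compute
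\[
\delta^{-1}(Y\iota-1)(f)=-\partial(f)-\bar f\eta,\qquad
\delta^{-1}(Y\iota-1)(f\eta)=-\partial(f)\,\eta .
\]
So $N$ is stable under $\delta^{-1}(Y\iota-1)$. As $N$ is an $E$-module, it is stable under all four generators.

For $f\in E$, both $(1+\iota)f=f+\bar f$ and $(1+\iota)(f\eta)=\partial\big(f(1-Y)\big)$ lie in $\cZ$. Thus $\ee N\subset\cZ$. The opposite inclusion holds because $\ee$ is the identity on $\cZ$.
\end{proof}

\subsection{Proof of Theorem \ref{mainthm:deform}}
By Lemma \ref{lem:cubic}, the triple $(x,y_t,z_t)$ defines a morphism $Z\to S_t$. It equals $\varpi$ when $t=(1,1)$. Composing with $\widetilde\alpha$ proves (1).

For (2), regard $H^+$ as a $\cZ$-algebra by Theorem \ref{mainthm:lift}, and put
\[
N_K=H^+\otimes_{\cZ}N .
\]
This module is generated over $H^+$ by $1,X,\eta,X\eta$, and it does not depend on $t$. The action of $\HH_t$ on $N$ is $\cZ$-linear, so it induces an $H^+$-linear action on $N_K$. The elements $\mathsf x,\mathsf y,\mathsf z$ act as claimed by Proposition \ref{prop:operators}. The image of an idempotent commutes with base change, so Proposition \ref{prop:lattice} gives $\ee N_K\cong H^+\otimes_\cZ\ee N\cong H^+$. \qed

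\section{Examples}\label{sec:examples}

\begin{example}\label{ex:trefoil}
We illustrate Proposition \ref{prop:Nakayama} for the trefoil. Here $\pi=\langle u,v\mid uvu=vuv\rangle$, with $m=u$ and $\ell=(uv)^3u^{-6}$. Put $\omega=\tr(uv)$. By \eqref{eqn:CH},
\[
uvu=\omega u-v^{-1},\qquad vuv=\omega v-u^{-1},\qquad v^{-1}-u^{-1}=u-v .
\]
The braid relation therefore gives $(\omega-1)(u-v)=0$, so $\omega-1$ annihilates $\fc$. We may take $\theta=2-\omega$, which lies in $J$ because
\[
2-\omega=-(x^2-4)-(\omega-x^2+2).
\]
Moreover $(uv)^3=(\omega^2-1)uv-\omega=(\omega^2-1)u^2-\omega$, and so
\[
\ell=(\omega^2-1)\,m^{-4}-\omega\,m^{-6}.
\]
On the abelian component $\omega=x^2-2$ this reads $\ell=1$. On the nonabelian component $\omega=1$ it reads $\ell=-m^{-6}$. We recover the two factors of the $A$-polynomial.
\end{example}

\begin{example}\label{ex:ZHS}
The assumption that $m$ normally generates $\pi$ cannot be weakened to the assumption that it generates the abelianization. Let $\Sigma$ be an integral homology sphere other than $S^3$. By a theorem of Zentner \cite{Zen}, there is an irreducible representation $\rho:\pi_1(\Sigma)\to\SL_2(\C)$.

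Choose a knot $K\subset\Sigma$ representing a class $\gamma$ with $\rho(\gamma)\neq\pm1$, and restrict $\rho$ to the complement of $K$. Then $\rho(m)=1$, so $H^+[m^{\pm1}]$ acts by scalars. But $\rho(\ell)$ is conjugate to $\rho(\gamma)$, which is not a scalar. Hence \eqref{eqn:BH} fails for $K$. Together with Theorem \ref{mainthm:BH}, this shows that $S^3$ is the only integral homology sphere in which \eqref{eqn:BH} holds over $\C$ for every knot.
\end{example}

\begin{example}\label{ex:rank3}
Corollary \ref{cor:reps} has no analogue for $\SL_3$, for any nontrivial knot $K\subset S^3$. Kronheimer and Mrowka \cite{KM} proved that the fundamental group of $+1$ surgery on $K$ has an $\mathrm{SU}(2)$-representation $\rho$ with non-cyclic image. After conjugation we have $\rho(m)=\operatorname{diag}(M,M^{-1})$ with $M\neq\pm1$, and $\rho(\ell)=\rho(m)^{-1}$.

Let $\chi$ be the one-dimensional representation of $\pi$ with $\chi(m)=M$. In $\rho\oplus\chi$, the meridian and longitude act by
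\[
\operatorname{diag}(M,M^{-1},M)\qquad\text{and}\qquad\operatorname{diag}(M^{-1},M,1).
\]
The second matrix is not a polynomial in the first, since its first and third entries differ. Twisting by a one-dimensional representation rescales the first matrix and fixes the second, so the same failure occurs in $\SL_3(\C)$.
\end{example}

\end{document}
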